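\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[matrix, arrow]{xy}
\usepackage[colorlinks=true]{hyperref}

\title{Unreduced Khovanov-Rozansky Homology Detects Conway Mutation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}
\newcommand\bHom{\overline{\Hom}}
\newcommand\id{\mathrm{id}}
\newcommand\pr{\mathrm{pr}}
\newcommand\ev{\mathrm{ev}}
\newcommand\sln{\mathfrak{sl}(n)}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\KK{\mathbb K}
\newcommand\Aa{\mathbb A}
\newcommand\BB{\mathcal B}
\newcommand\CC{\mathcal C}
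\newcommand\ZZ{\mathcal Z}
\newcommand\xto{\xrightarrow}
\newcommand\eps{\varepsilon}

\begin{document}

\begin{abstract}
We construct a pair of mutant knots whose unreduced $\sln$ homologies differ for
every $n\ge3$. The pair is also distinguished by the $\sln$ analog of
Rasmussen's invariant, and by the filtered homology of every separable potential
of degree at least $3$.
\end{abstract}

\maketitle

\section{Introduction}

The $\sln$ polynomials cannot tell a knot from its Conway mutants, and it is
natural to ask whether their categorifications can. Most work on this question
concerns $n=2$. Wehrli~\cite{wehrli1} found mutant links with different Khovanov
homology, using a mutation that does not preserve components. For knots,
Bloom~\cite{bloom} and Wehrli~\cite{wehrli2} proved invariance over $\Z_2$.
Kotelskiy, Watson and Zibrowius proved invariance over any field of Rasmussen's
invariant~\cite{kwz1} and, recently, of reduced Khovanov homology~\cite{kwz2}.

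For the $\sln$ homology of Khovanov and Rozansky~\cite{kr}, the principal result
is due to Jaeger~\cite{jaeger}: if $n$ is odd, a component-preserving positive
mutation does not change the reduced homology. Lobb~\cite{lobb-twist} gave
infinite families of mutant knots with isomorphic reduced homologies. The full
statement one would hope for is that $\sln$ homology itself is unchanged by every
mutation of knots. Jaeger also raised the question for the concordance invariants
that come from deformations of the theory~\cite{gornik,lobb,wu}. We show that
both statements fail for all $n\ge3$.

Write $H_n^{h,q}$ for unreduced $\sln$ homology with rational or complex
coefficients. A monic polynomial $P\in\C[x]$ of degree $n$ with distinct roots is
called a \emph{separable potential}. It determines a filtered homology $H_P$, and
each of its roots $r$ determines a concordance homomorphism $s_{P,r}$, due to
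Lewark and Lobb~\cite{ll}. We normalize $s_{P,r}$ to be a $q$-degree, so that it
is $2(n-1)$ times their slice-torus invariant. The $\sln$ Rasmussen invariant of
Lobb and Wu is $s_n=s_{x^n-1,1}$.

\begin{theorem}\label{main}
There are knots $K$ and $K'$, related by a single Conway mutation, such that $K$
is slice and the following hold for every $n\ge3$.
\begin{itemize}
\item[(a)] The bigraded vector spaces $H_n(K)$ and $H_n(K')$ are not isomorphic.
In fact,
\[\sum_h(-1)^h\dim H_n^{h,\,1-n-2nh}\]
equals $1$ for $K$ and $0$ for $K'$.
\item[(b)] For every separable potential $P$ of degree $n$ and every root $r$ of $P$,
\[s_{P,r}(K)=0\qquad\text{and}\qquad
s_{P,r}(K')=\begin{cases}2&\text{if }P''(r)\ne0,\\0&\text{if }P''(r)=0.\end{cases}\]
\item[(c)] For every separable potential $P$ of degree $n$, the filtered vector
spaces $H_P(K)$ and $H_P(K')$ are not isomorphic.
\end{itemize}
\end{theorem}

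Taking $P=x^n-1$ and forming connected sums, we get the following.

\begin{corollary}
For $n\ge3$, the invariant $s_n$ is not preserved by mutation. It is unbounded on
the set of knots obtained from slice knots by sequences of mutations.
\end{corollary}

The knots have explicit diagrams with $61$ crossings, and the proof needs no
computer calculation. We work with complexes over a two-object category that does
not depend on $n$. In the complex of our inner tangle, the potential enters
through a single coefficient, which specializes to $\frac12P''(r)t^{n-2}$. Here $t$
is the deformation parameter. The inner tangle is a product of two factors, and
mutation reverses their order. The identity map of the inner tangle gives the
generator for $K$. For $K'$, the corresponding map fails to be a cycle at order
$t^{n-2}$, because the two factors do not commute. This gives (b) and (c), and a
bound on $t$-torsion then gives (a).

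We add three comments on the scope of the result.
\begin{itemize}
\item Our mutation is negative. Thus the words ``reduced'' and ``positive'' cannot
both be removed from Jaeger's theorem, even for knots. We do not decide whether a
positive mutation of a knot can change $H_n$ or $s_n$.
\item The potentials treated in \cite{jaeger} correspond to odd polynomials $P$,
reduced at $r=0$. They fall under the second case of (b).
\item The argument needs $t^{n-2}$ to vanish at $t=0$, so it says nothing about $n=2$.
\end{itemize}

Section~\ref{s-def} fixes conventions and Section~\ref{s-top} constructs the knots.
Section~\ref{s-twist} describes the effect of a full twist on a complex, and
Section~\ref{s-inner} applies this to the inner tangle. Section~\ref{s-mut}
contains the obstruction to commuting the two factors. Theorem~\ref{main} is
proved in Section~\ref{s-proof}.

\section{Definitions}\label{s-def}

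A Conway mutation rotates a $2$-tangle inside a knot by $180$ degrees. It is
\emph{positive} if the orientations at the endpoints still match afterwards, and
\emph{negative} if the orientation of the tangle has to be reversed.

All our $2$-tangles have two incoming ends at the bottom and two outgoing ends at
the top. The product $X\cdot X'$ places $X$ below $X'$. We write $\bar X$ for the
mirror image of $X$ in a horizontal plane, with its orientation reversed. Let $I$
be the pair of vertical arcs and $B$ the singular crossing. Let $\sigma$ be the
crossing whose complex has the form $B\to I$; this is the positive crossing in the
convention of \cite{jaeger}.

We use the equivariant theory of Krasner~\cite{krasner-eq} and Wu~\cite{wu-eq}. Its
ground ring $\KK$ is the polynomial ring over $\C$ on the coefficients of a generic
monic polynomial $\Pi(x)$ of degree $n$. Edge variables have $q$-degree $2$, and
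differentials raise the homological degree $h$ by one. The object $X[m]$ is $X$
moved down by $m$ in homological degree. We suppress shifts in the $q$-grading and
in the $\Z_2$-grading of matrix factorizations. The symbol $\Hom$ denotes the
complex of maps of all degrees.

The complex $C(K)$ of a knot with a marked edge $x_1$ consists of free modules over
$\Aa_1=\KK[x_1]/(\Pi(x_1))$. A separable potential defines a map $\KK\to\C[t]$ by
$\Pi(x)\mapsto t^nP(x/t)$, and a root $r$ extends it to $\Aa_1$ by $x_1\mapsto rt$. Put
\[C_P(K)=C(K)\otimes_\KK\C[t],\qquad C_{P,r}(K)=C(K)\otimes_{\Aa_1}\C[t].\]
Modulo torsion, the homology of $C_P(K)$ is the Rees module of $H_P(K)$, and the
homology of $C_{P,r}(K)$ is one copy of $\C[t]$ with $h=0$. We shift $q$-degrees up
by $n-1$, so that the generator for the unknot has degree $0$. Then $s_{P,r}(K)$ is
the degree of the generator for $K$, and it vanishes on slice knots~\cite{ll}.
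With the same shift, $C_{x^n-1,1}(K)/t^n$ computes $H_n(K)$.

For a $2$-tangle, let $x_1,x_2$ be the variables at the bottom and $y_1,y_2$ those
at the top, from left to right. Put
\[\Aa=\Aa_1[x_2],\qquad u=x_1-y_2,\qquad v=x_1-y_1,\qquad w=x_1-x_2 .\]
Division with remainder in $\Aa[x]$ gives
\[\Pi(x)=(x-x_1)(x-x_2)Q(x)+a\,(x-x_1),\]
where $a$ and the coefficients of $Q$ are given by symmetric polynomials in
$x_1,x_2$. Let $\ZZ$ be the polynomial ring on $x_1+x_2$ and the non-leading
coefficients of $Q$, and let $\zeta=Q(x_1)$. Then
\[\Aa=\ZZ[w,a],\qquad \Pi(x_2)=-wa,\qquad \Pi'(x_1)=a+w\zeta .\]

We will use the following standard facts; see \cite{kr,krasner-eq,wu-eq,rasmussen}
for the first three.
\begin{itemize}
\item[(K1)] The complex of a tangle is an invariant up to homotopy equivalence, and
gluing corresponds to tensor product. Variables on the same component act by
homotopic maps.
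\item[(K2)] Up to a shift depending only on $n$, the complex $\Hom(X,X')$ is
equivalent to the complex of the closure of $X'\cdot\bar X$.
\item[(K3)] We have $\End(I)=\Aa/(\Pi(x_2))$. Over $\Aa/(a)$, the modules
$\Hom(I,B)$ and $\Hom(B,I)$ are free on maps $i$ and $p$ of degree $1$, and $\End(B)$
is free on $1$ and $y_1$. Both $ip$ and $pi$ equal $u$. Symmetric polynomials in the
$x$'s and in the $y$'s act in the same way, and $v=0$ on $I$. Products are given by
the rules for Soergel bimodules on two strands. In particular, $B\cdot B$ is the sum
of two copies of $B$, shifted by $\pm1$.
\item[(K4)] Consider a full twist on two oppositely oriented strands. Let $\Gamma_0$
be the untwisted strands, and let $\Gamma_1$ be the other crossingless diagram, with
variables $x,x'$ on its arcs. If $s$ denotes the saddle map, the complex of the
twist is equivalent to
\[\Gamma_1\xto{x-x'}\Gamma_1\xto{s}\Gamma_0\qquad\text{or}\qquad
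\Gamma_0\xto{s}\Gamma_1\xto{x-x'}\Gamma_1,\]
according as its crossings are of type $\sigma^{-1}$ or $\sigma$.
\end{itemize}
Krasner~\cite{krasner} proves (K4) for $\Pi=x^n$. The same Gaussian eliminations
apply over $\KK$, and degrees together with $d^2=0$ leave no room for corrections to
the two maps.

Let $\CC$ be the graded additive category generated by $I$ and $B$. By (K3),
\[\CC=\BB\otimes\ZZ,\]
where $\BB$ has the morphism spaces
\begin{gather*}
\End(I)=E:=\C[u,a]/(ua),\qquad \End(B)=\C[u,v]/(uv),\\
\Hom(I,B)=\C[u]\,i,\qquad \Hom(B,I)=\C[u]\,p .
\end{gather*}
Apart from its grading, this is the algebra that Kotelskiy, Watson and Zibrowius
use for $n=2$ in \cite{kwz1}. The subcategory $\BB$ is closed under products, and
products are linear in $a$. We have $a=0$ on $B$, and on every object $w=u+v$ and
$y_1-y_2=u-v$. Maps between complexes over $\BB$ are taken in $\BB$ unless stated
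otherwise.

The $q$-degree of $a$ is $2n-2$. Giving $a$ degree $2$ instead defines a second
grading $q'$ on $\BB$, and we put $\delta=h+q'/2$. Differentials raise $\delta$ by
one. Setting $B$ equal to zero defines a full functor $X\mapsto X/B$ from $\BB$ to
free $\C[a]$-modules, which respects products.

The complexes of $\sigma$ and $\sigma^{-1}$ are $F=[B\xto{p}I]$ and
$F^{-1}=[I\xto{i}B]$. Up to a shift, $F\cdot B\simeq B\simeq B\cdot F$. For $m>0$,
\[F^m\simeq[\cdots\xto{v}B\xto{u}B\xto{v}B\xto{p}I],\qquad
F^{-m}\simeq[I\xto{i}B\xto{v}B\xto{u}B\xto{v}\cdots],\]
with $m$ copies of $B$. In these complexes, $I$ has degree zero in all gradings. We put
\[L=F^{-2}=[I\xto{i}B\xto{v}B].\]

\section{Topological considerations}\label{s-top}

Let $\tau X$ be obtained from $X$ by giving its two right-hand ends a full twist
around each other, in the direction for which $\tau\sigma=\sigma^{-1}$. Let $\mu X$ be
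obtained by rotating $X$ by $180$ degrees about the horizontal axis in the plane of
the diagram, and reversing its orientation. Let $G_0$ be the $3$-braid
$\sigma_2\sigma_1^3\sigma_2$ with its third strand closed up on the right, where each
$\sigma_k$ is a crossing of type $\sigma$.

\begin{definition}
Put
\begin{gather*}
G=G_0\cdot\sigma^{-4},\qquad S=\tau^{-3}(\sigma^{-2}),\qquad
A=\tau(\sigma^2),\qquad Y=\tau^3(\sigma^{-1}),\\
T=\tau^3(G\cdot S),\qquad T'=\tau^3(S\cdot G).
\end{gather*}
Let $K$ and $K'$ be the closures of
\[(T\cdot A)\cdot\overline{T\cdot A\cdot Y}\qquad\text{and}\qquad
(A\cdot T')\cdot\overline{T\cdot A\cdot Y},\]
respectively.
\end{definition}

\begin{lemma}\label{topology}
$K$ and $K'$ are knots related by a negative mutation, and $K$ is slice. Moreover,
$\sigma\cdot A$ is isotopic to $A\cdot\sigma$.
\end{lemma}
\begin{proof}
The tangles $G$, $S$, $A$, $T$ and $T'$ are string links, and $Y$ consists of two arcs
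that exchange sides. Hence both closures are knots.

The operation $\mu$ reverses products, commutes with $\tau$, and fixes $\sigma$ and
$G_0$. It fixes $G$ as well, since full twists commute with every $2$-tangle. Thus
$\mu(T\cdot A)=A\cdot T'$.

For a string link $X$, the product $\bar X\cdot X$ is concordant to $I$. So $K$ is
concordant to the closure of $\bar Y$, which is the unknot.

A flype moves $\sigma$ past $A$ at the cost of flipping $A$ about the vertical axis.
As $A$ is rational, it is isotopic to its flip~\cite{kl}.
\end{proof}

From now on we use the same letter for a tangle and its complex.

\section{Behavior of the Khovanov-Rozansky complex under twisting}\label{s-twist}

By (K1) and (K4), $\tau$ induces an autoequivalence of the homotopy category of
bounded complexes over $\CC$. It preserves the action of $\Aa$ up to homotopy. We
identify it with a twist functor of the kind studied by Seidel and Thomas~\cite{st}.

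\begin{lemma}\label{twist}
Up to a fixed shift, which we drop, there is a natural equivalence
\[\tau X\simeq\Cone\bigl(\ev\colon\Hom_\CC(I,X)\otimes^{\mathbf L}_{\Aa}I\to X\bigr).\]
In particular, $\tau$ restricts to an autoequivalence on complexes over $\BB$. There
it is given by the same formula with $\BB$ and $\C[u,a]$ in place of $\CC$ and $\Aa$,
and it respects both $q$ and $q'$.
\end{lemma}
\begin{proof}
Gluing $\Gamma_1$ to the right of $X$ closes up the right-hand side of $X$ and adds a
new arc. The partial closures of $I$ and $B$ are direct sums of arcs. So the result is
$\Hom_\CC(I,X)\otimes_{\Aa_1}I$, and the saddle is the evaluation map. In the first
complex of (K4), the other map is the difference of the actions of $x_2$ on the two
tensor factors. Since $\Hom_\CC(I,X)$ is free over $\Aa_1$, the cone of this map is the
derived tensor product over $\Aa=\Aa_1[x_2]$.

Now $\Hom_\CC(I,X)$ is also free over $\ZZ$. We may therefore compute the derived
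tensor product, naturally in $X$, from the Koszul complex on $w$ and $a$ instead. This
gives the formula over $\BB$. The restricted functor is fully faithful. It is
essentially surjective because its image contains $I$ and $F^{-1}$, by the first two
computations below.
\end{proof}

The next complexes are instances of the known zigzag form of twist regions and
rational tangles; compare \cite{krasner,higgins}.

\begin{lemma}\label{zigzags}
We have $\tau I\simeq I[2]$. Up to shifts, $\tau F\simeq F^{-1}$ and
\begin{align*}
A&\simeq[I\xto{a}I\xto{i}B\xto{v}B\xleftarrow{i}I],\\
N:=\tau^3B&\simeq[I\xto{a}I\xto{u}I\xto{a}I\xto{u}I\xto{a}I\xto{i}B],\\
Y&\simeq[I\xto{u}I\xto{a}I\xto{u}I\xto{a}I\xto{u}I\xto{a}I\xto{i}B],\\
\tau^{-3}F^{-1}&\simeq[B\xto{p}I\xto{a}I\xto{u}I\xto{a}I\xto{u}I].
\end{align*}
The functor $\tau^3$ takes $v\in\End(B)$ to multiplication by $v$ on $N$.
\end{lemma}
\begin{proof}
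Tensoring $I$ with the resolutions of the $\C[u,a]$-modules $E$, $\C[a]$ and $\C[u]$
gives $[I\xto{0}I]$, $[I\xto{u}I]$ and $[I\xto{a}I]$. The cohomology of $\Hom(I,X)$ is
$E\cdot\id$ for $X=I$, is $\C[a]\cdot\id$ for $X=F$, and is $\C[u]\,i\oplus\C[a]\cdot\id$
for $X=F^2$. Cancelling one identity map in the cone gives the first three formulas.

As $\tau$ fixes $I$ up to a shift, the cohomology of $\Hom(I,\tau^mB)$ is one copy of
$\C[u]$, and that of $\Hom(I,\tau^mF^{-1})$ is one copy of $\C[a]$. It is therefore
the kernel of the first arrow of the complex. Inductively, each further twist
prefixes $I\xto{a}I$ or $I\xto{u}I$, as displayed. For the last displayed complex, the
cohomology of $\Hom(I,-)$ is generated by the inclusion of the final $I$, and $\tau$
deletes the last two terms. So $\tau^2$ takes this complex to $F$.

Finally, $v$ acts as zero on $\Hom(I,X)$ for every $X$, which gives the last statement.
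\end{proof}

We normalize $N$ and $Y$ so that their first term has degree zero in all gradings, and
write $\pr$ for the projection to that term. We normalize $A$ so that it contains $L$
as a subcomplex. Then $A$ lies in homological degrees $-1$ to $2$, and
\begin{equation}\label{coneA}
A=\Cone\bigl((U,V)\colon I[-2]\oplus I\to L\bigr).
\end{equation}
Here $U$ is the map $i$ into the last term of $L$, and $V$ is the map $a$ into its
first term. Both have $\delta=1$. In $A$, $N$, $Y$, $L$ and $L^2$, every copy of $I$ has
$\delta=0$ and every copy of $B$ has $\delta=\frac12$.

\section{The Khovanov-Rozansky complex of the inner tangle}\label{s-inner}

Only the factor $G_0$ involves the coefficients of $Q$. The closures of
$G_0\cdot\sigma^m$ are the $(-2,3,m)$ pretzel links, which Lewark and Lobb~\cite{ll}
used to show that $s_{P,r}$ depends on the potential.

\begin{proposition}\label{gadget}
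Up to a shift, $G_0\simeq\Cone(\zeta c_0\colon W_0\to F^4)$, where
\[W_0=[I\xto{a}I\xto{i}B\xto{v}B]\]
and the only component of $c_0$ is the map $i$ from the first term of $W_0$ to the
first term of $F^4$.
\end{proposition}
\begin{proof}
The two crossings $\sigma_2$ form a twist as in (K4). Hence $G_0$ is the total complex of
\[\Hom_\CC(I,F^3)\otimes_{\Aa_1}I\xto{\ev}F^3\xto{v}F^3 .\]
The cohomology of $\Hom_\CC(I,F^3)$ is $\Aa_1\cdot\id$ in degree $0$ and
$\Aa_1/(\Pi'(x_1))\cdot i$ in degree $-2$. Moreover $\Pi'(x_1)\,i=u\zeta i$ is the
boundary of $\zeta i$. So we may replace the first of the three complexes by
$I\oplus[I\xto{a+u\zeta}I]$. Its first summand cancels the copy of $I$ in the middle
complex, leaving
\[\xymatrix@C=3.5em@R=1.6em{
I_2\ar[r]^{-a-u\zeta}\ar[d]_{\zeta i}&I_1\ar[d]^{i}\\
B_3\ar[r]^{u}\ar[d]_{v}&B_2\ar[r]^{v}\ar[d]^{v}&B_1\ar[d]^{v}\\
B_3'\ar[r]^{-u}&B_2'\ar[r]^{-v}&B_1'\ar[r]^{-p}&I'.}\]
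Replace the summand $B_3$ by the image $\tilde B_3$ of $(\id,-p)\colon B\to B_3\oplus I_1$,
and replace $B_1$ by the image $\tilde B_1$ of $(\id,\id)\colon B\to B_1\oplus B_2'$.
Since $pi=ip=u$, the arrows are now, up to sign,
\[I_2\xto{a}I_1\xto{i}B_2\xto{v}\tilde B_1,\qquad
\tilde B_3\xto{v}B_3'\xto{u}B_2'\xto{v}B_1'\xto{p}I',\qquad
I_2\xto{\zeta i}\tilde B_3 .\qedhere\]
\end{proof}

We will not compute $T$ completely. It suffices to compare it with $N$ and with one
more complex. Put
\[R_0=[I\xto{i}B\xto{v}B\xto{p}I]\]
in homological degrees $0$ to $3$, and $R=\tau^3R_0$. Applying $\tau^3$ to the last three
terms of $R_0$ gives a complex $R^+$, and applying it to the middle two terms gives
$R'=[N\xto{v}N]$. There are exact triangles
\begin{equation}\label{triangles}
R^+\to R\to I[6],\qquad I[3]\to R^+\to R'.
\end{equation}
By Lemma~\ref{zigzags}, there are inclusions of subcomplexes $L\subset A\subset R'$, and
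$R'/A$ consists of copies of $I$ with $h\le0$. The inclusion $L\to R'$ lifts to $R^+$,
because $\Hom(L,I[3])$ lies in negative homological degrees. Let
\[\lambda\colon L\to R\]
be the resulting map.

\begin{proposition}\label{inner}
Up to a common shift, each of $T$ and $T'$ is equivalent to a complex
$\Cone(\zeta c\colon W\to L)$, where $W$ and $c$ are defined over $\BB$ and have the
following properties.
\begin{itemize}
\item[(a)] Multiplication by $a$ is null-homotopic on $W$.
\item[(b)] $c/B=0$.
\item[(c)] The map $U\circ\pr\colon N\to L$ factors through $c$ up to homotopy.
\item[(d)] $\lambda c\simeq0$.
\end{itemize}
\end{proposition}
\begin{proof}
We treat $T$; for $T'$, write the products with $S$ in the opposite order. Multiply
Proposition~\ref{gadget} by $F^{-4}$, keeping the names $W_0$ and $c_0$, to get
$G\simeq\Cone(\zeta c_0\colon W_0\to I)$. The element $\zeta\in\Aa$ can be moved through
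string links and twists by (K1). Since $\tau^3S\simeq L$, we may take
\[W=\tau^3(W_0\cdot S),\qquad c=\tau^3(c_0\cdot S).\]
These are defined over $\BB$ by Lemma~\ref{twist}.

(a) In Proposition~\ref{gadget}, the identity map from the second term of $W_0$ to the
first is a null-homotopy for $a$. Products and $\tau$ preserve this property.

(b) The projection $L\to I$ factors through $F^{-1}$. So its image under $\tau^{-3}$
factors through a map $f\colon\tau^{-3}F^{-1}\to I$. The cohomology of
$\Hom(\tau^{-3}F^{-1},I)$ is one copy of $\C[a]$, like that of $\Hom(F^{-1},I)$. By
Lemma~\ref{zigzags}, it consists of the maps from the last term that vanish after
composing with $u$. We may thus assume that $f$ is divisible by $a$ as a graded map.
Since $ac_0=0$, we get $c_0\cdot f=0$. Therefore $W\to L\to I$ is null-homotopic, and so
$c/B\simeq0$. Lifting the null-homotopy to $\BB$, we can change $c$ within its homotopy
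class so that $c/B=0$.

(c) In Proposition~\ref{gadget}, the map $p$ into the first term of $W_0$ is a chain map
$B\to W_0$. Its composite with $c_0$ is $u$, which generates the kernel of $v$ on
$\End(B)$, and hence the cohomology of $\Hom(B,F^4)\simeq\Hom(B,I)$. After multiplying by
$F^{-4}$, we thus have a map $\varphi\colon B\to W_0$ with $c_0\varphi\simeq p$. Put
$e=\tau^{-3}U\colon I\to S$. Then
\[(c_0\cdot S)\circ(\varphi\cdot e)\simeq\pm\,e\circ p .\]
Now apply $\tau^3$. The map $\tau^3p$ generates the cohomology of $\Hom(N,I)$, so it is a
nonzero multiple of $\pr$.

(d) As a complex of Soergel bimodules, $R_0$ is exact, so it is contractible as a complex
of left modules and as a complex of right modules. Hence $B\cdot R_0\simeq0\simeq R_0\cdot B$.
It follows that $F^m\cdot R_0\simeq R_0\simeq R_0\cdot F^m$ for all $m$, without any shift.
The map $c_0$ factors through a map $F^{-4}\to I$ of homological degree $-4$. So
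$c_0\cdot R_0$ factors through an endomorphism of $R_0$ of degree $-4$, which must be zero.
With $\lambda_0=\tau^{-3}\lambda\colon S\to R_0$, we obtain
\[\lambda_0\circ(c_0\cdot S)=\pm(c_0\cdot R_0)\circ(W_0\cdot\lambda_0)\simeq0 .\qedhere\]
\end{proof}

\section{The effect of mutation on the inner tangle}\label{s-mut}

In this section all complexes are defined over $\BB$. Since $A$ is the image of $I$ under
an autoequivalence, the cohomology of $\End(A)$ is $E$, concentrated in homological
degree $0$. Both $x_1-x_2$ and $y_1-y_2$ act on it as $u$.

Lemma~\ref{topology} gives an equivalence $F\cdot A\simeq A\cdot F$ over $\CC$. Setting the
generators of $\ZZ$ to zero gives one over $\BB$. In particular there is an equivalence
\[\beta\colon L\cdot A\to A\cdot L .\]
It is unique up to homotopy and a scalar, so we may take it to be homogeneous in all
gradings. We have $L/B=\C[a]$ and $A/B=[\C[a]\xto{a}\C[a]]\oplus\C[a]$. Thus $\beta/B$ is a
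self-equivalence of $A/B$, and $\beta$ has degree zero in all gradings. We scale $\beta$ so
that the entry of $\beta/B$ on the summand $\C[a]$ is $1$.

The next lemma is where the order of the factors matters.

\begin{lemma}\label{order}
The maps $\beta\circ(U\cdot A)$ and $A\cdot U$ from $A$ to $A\cdot L$ are linearly independent
in cohomology.
\end{lemma}
\begin{proof}
Let $D=[I\xto{u}I]$, in homological degrees $-1$ and $0$. There is an exact triangle
\[D\xto{(i,\id)}F\xto{U'}F^{-1}[2],\]
where $U'$ is the identity on $B$. Both $U'$ and $U$ generate the degree $2$ cohomology of
their $\Hom$ complexes. Hence $F\cdot U$ and $U\cdot F$ are nonzero multiples of $U'$, and up
to a shift
\[\Cone(U)\simeq D\cdot F^{-1}\simeq F^{-1}\cdot D .\]
If $U\cdot A\simeq0$, then a shift of $A$ is a summand of $D\cdot F^{-1}\cdot A$. This is
impossible, because $x_1-x_2$ is null-homotopic on the latter but not on $A$. In the same
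way, $A\cdot U\not\simeq0$.

Suppose that the two maps are proportional. Multiplying by $F$ on the left and using
$F\cdot A\simeq A\cdot F$, we see that $U'\cdot A$ and $A\cdot U'$ are isomorphic as arrows in
the homotopy category. By the triangle, so are $D\cdot A\to F\cdot A$ and
$A\cdot D\to A\cdot F$. The isomorphism $D\cdot A\to A\cdot D$ carries the inclusion of $A$ to a
nonzero multiple of the inclusion of $A$, because $H^0\Hom(A,A\cdot D)=E/(u)$ is
one-dimensional in $q$-degree $0$. Thus the inclusions $A\to F\cdot A$ and $A\to A\cdot F$ are
isomorphic arrows. Taking their cones gives
\[B\cdot A\simeq A\cdot B .\]

On the other hand, $V\cdot B$ and $B\cdot V$ vanish, since $a=0$ on $B$. So \eqref{coneA}
gives, up to shifts of the summands,
\[A\cdot B\simeq B\oplus[B\xto{u+v}B],\qquad B\cdot A\simeq B\oplus[B\xto{u-v}B].\]
The cohomology of $\Hom(B,-)$ is $\End(B)\oplus\End(B)/(u\pm v)$ in the two cases. Only the
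first contains an element killed by $u+v$ and not by $u-v$. This is a contradiction.
\end{proof}

\begin{lemma}\label{vanishing}
The complex $\Hom(A,A\cdot A)$ has no cohomology with $\delta=0$.
\end{lemma}
\begin{proof}
Let $m\in\{1,2\}$. The only maps $I\to L^m$ with $\delta=0$ are the multiples of the
inclusion of the first term, which is not a cycle. So the $\delta=0$ cohomology of
$\Hom(I,L^m)$ vanishes. That of $\Hom(L,L^m)\simeq\Hom(I,L^{m-1})$ vanishes for $m=2$, and
is spanned by the identity for $m=1$. The identity does not extend over $A$, because
$U\not\simeq0$. By \eqref{coneA}, $\Hom(A,L^m)$ has no cohomology with $\delta=0$.

The complex $A\cdot L$ is filtered by $L^2$ and two copies of $L$, with no shifts in $\delta$.
Hence $\Hom(A,A\cdot L)$ has no such cohomology either.

Finally, apply \eqref{coneA} to the last factor of $A\cdot A$. The $\delta=0$ cohomology of
the two copies of $\End(A)$ is spanned by their identities. The connecting map sends these
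to $A\cdot U$ and $A\cdot V$, which have different homological degrees. The first is nonzero
by Lemma~\ref{order}, and the second is nonzero modulo $B$.
\end{proof}

Write $(W,c)$ and $(W',c')$ for the data that Proposition~\ref{inner} assigns to $T$ and
$T'$. Then $X_1=T\cdot A\cdot Y$ and $X_2=A\cdot T'$ take the form
\begin{equation}\label{cones}
X_k\simeq\Cone(\zeta c_k\colon W_k\to S_k),
\end{equation}
where
\begin{align*}
W_1&=W\cdot A\cdot Y,&S_1&=L\cdot A\cdot Y,&c_1&=c\cdot A\cdot Y,\\
W_2&=A\cdot W',&S_2&=A\cdot L,&c_2&=A\cdot c'.
\end{align*}
Let $\gamma=\beta\cdot\pr\colon S_1\to S_2$. We show that $\gamma$ is not compatible with $c_1$
and $c_2$, even after $w$ and $a$ have been made null-homotopic. Put
\[\bHom(X,X')=\Hom(X,X')\otimes\Lambda[\theta_1,\theta_2],\qquad d\theta_1=w,\quad d\theta_2=a .\]
The $\theta_k$ have $h=-1$ and $\delta=0$. Composition extends to $\bHom$ because $w$ and $a$
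are central.

\begin{proposition}\label{obstruction}
In the cohomology of $\bHom$, the following hold.
\begin{itemize}
\item[(a)] Every class $S_1\to S_2$ with $h=q=0$ is a multiple of $\gamma$.
\item[(b)] There is no class $g\colon W_1\to W_2$ with $\gamma c_1=c_2g$.
\end{itemize}
\end{proposition}
\begin{proof}
(a) Filter $\bHom(S_1,S_2)$ by the terms of $Y$ and the monomials in the $\theta_k$. The first
term of $Y$ and the monomial $1$ give the subcomplex $\Hom(L\cdot A,A\cdot L)$, with cohomology
$E\beta$. All other graded pieces have their cohomology in negative homological degrees.

(b) Suppose that $g$ exists. Compose the equation with $A\cdot\lambda$, and use
Proposition~\ref{inner}(c) and (d). We find that
\[(A\cdot\lambda)\circ\gamma\circ\bigl((U\circ\pr)\cdot A\cdot Y\bigr)=0
\quad\text{in}\quad H^2\,\bHom(N\cdot A\cdot Y,\,A\cdot R).\]
The source lies in homological degrees at least $-1$, while $A\cdot I[3]$ and $A\cdot I[6]$ lie
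in degrees at most $-1$. By \eqref{triangles}, we may therefore replace $R$ by $R'$ and $\lambda$
by the inclusion. The class in question is then the image of
\[\xi\colon A\xto{\beta\circ(U\cdot A)}A\cdot L\subset A\cdot A\]
under the inclusion of complexes
\begin{equation}\label{inclusion}
\Hom(A,A\cdot A)\subset\bHom(N\cdot A\cdot Y,\,A\cdot R')
\end{equation}
induced by the two projections $\pr$ and by $A\subset R'$. The class $\xi$ has $h=2$ and $\delta=1$.

If $\xi$ were zero, then by \eqref{coneA} we could write
$\beta\circ(U\cdot A)=(A\cdot U)g_1+(A\cdot V)g_2$. Here $g_2\in H^2\End(A)=0$, and
$g_1\in H^0\End(A)$ has $q$-degree $0$, so it is a scalar. This contradicts Lemma~\ref{order}.
Hence $\xi\ne0$.

It remains to show that the quotient of \eqref{inclusion} has no cohomology with $h=1$ and
$\delta=0$, for then the image of $\xi$ is nonzero. Filter the quotient by the terms of $N$, $Y$
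and $R'/A$, and by the monomials in the $\theta_k$. The graded pieces are of three kinds.
\begin{itemize}
\item Pieces involving the term $B$ of $N$ or of $Y$. Their sources lie in degrees $h\ge5$ and
their targets in degrees $h\le4$, so they contain only maps with $h<0$.
\item The other pieces involving a term of $R'/A$. Each is a shifted copy of $\End(A)$, with its
cohomology in a degree $h\le0$.
\item Copies of $\Hom(A,A\cdot A)$, with no shift in $\delta$. Lemma~\ref{vanishing} applies to these.
\end{itemize}
None of them contributes.
\end{proof}

\section{Proof of the main Theorem}\label{s-proof}

Let $n\ge3$. By (K2), we have
\[C(K')\simeq\Hom_\CC(X_1,X_2),\qquad C(K)\simeq\Hom_\CC(X_1,T\cdot A),\]
up to the same shift. Each $S_k/B$ has a distinguished direct summand $\C[a]$. It comes from
the summand $\C[a]$ of $A/B$ and the first terms of $L$ and $Y$. As $c_k/B=0$, it gives a direct
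summand of $X_k/B$ too. Taking the entry of a map between these summands defines a chain map of
degree zero
\[\eps\colon\Hom_\CC(X_1,X_2)\to\ZZ[a]=\Aa/(w)=\Aa_1 .\]
The same entry is defined for maps $S_1\to S_2$, and $\eps(\gamma)=1$.

Define $\eps$ for $K$ in the same way. The cycle $T\cdot A\cdot\pr$ has $\eps=1$, so it generates
the homology of $C_{P,r}(K)$ modulo torsion. It has $h=q=0$, and $K$ is slice. Hence the common
shift above is zero.

Fix $P$ and $r$, and put $\kappa=\frac12P''(r)$. Extend $\Aa_1\to\C[t]$ to $\Aa$ by $x_2\mapsto rt$.
Then
\[w\mapsto0,\qquad a\mapsto P'(r)t^{n-1},\qquad\zeta\mapsto\kappa t^{n-2},\]
with $P'(r)\ne0$. The complexes
\begin{gather*}
\Hom_t(X,X')=\Hom_\CC(X,X')\otimes_\ZZ\C[t]\otimes\Lambda[\theta_1,\theta_2],\\
d\theta_1=w,\qquad d\theta_2=a-P'(r)t^{n-1},
\end{gather*}
compute $\Hom_\CC(X,X')\otimes^{\mathbf L}_\Aa\C[t]$, and they form a dg category. Since
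$\Aa=\Aa_1[w]$, the complex $\Hom_t(X_1,X_2)$ is equivalent to the cone of $w$ on $C_{P,r}(K')$.
Now $K'$ is a knot, so $w\simeq0$ by (K1), and
\begin{equation}\label{splitting}
\Hom_t(X_1,X_2)\simeq C_{P,r}(K')\oplus C_{P,r}(K')\,\theta_1 .
\end{equation}
The second summand has only torsion in homological degree $0$. The map $\eps$ extends to
$\Hom_t(X_1,X_2)\to\C[t]$ by $\theta_k\mapsto0$.

In this dg category, $\zeta$ is homotopic to $\kappa t^{n-2}$. So \eqref{cones} becomes
\[X_k\simeq\Cone(\kappa t^{n-2}c_k\colon W_k\to S_k),\]
by an isomorphism that is the identity modulo $B$. Let $\iota_k\colon S_k\to X_k$ be the inclusion.

\begin{lemma}\label{retraction}
If $\kappa\ne0$, there are cycles $\pi_k\in\Hom_t(X_k,S_k)$ such that
\[\pi_k\iota_k=t\qquad\text{and}\qquad t^{n-2}\iota_k\pi_k\simeq t^{n-1}.\]
The same holds for $T\cdot A$.
\end{lemma}
\begin{proof}
Write the differential of $X_k=W_k[1]\oplus S_k$ as
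$d(y,z)=(-dy,\ \kappa t^{n-2}c_ky+dz)$. By Proposition~\ref{inner}(a), there is a homotopy $H$ on
$W_k$ with $dH+Hd=t^{n-1}$. Put $\pi_k(y,z)=tz+\kappa c_kHy$. This is a chain map, and
$(y,z)\mapsto(-Hy,0)$ is a null-homotopy for $t^{n-1}-t^{n-2}\iota_k\pi_k$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{main}(b))]
If $\kappa=0$, the cones split, and $\gamma$ extends to a cycle with $\eps=1$. This cycle
generates the homology modulo torsion, so $s_{P,r}(K')=0$.

Let $\kappa\ne0$. The cycle $\iota_2\gamma\pi_1$ has $\eps=t$. Thus $\eps$ embeds the free part of
the homology of $C_{P,r}(K')$ in $\C[t]$, with image $(1)$ or $(t)$. We must show that every cycle
$g\in\Hom_t(X_1,X_2)$ with $h=q=0$ has $\eps(g)=0$.

Consider the components $g_S\colon S_1\to S_2$, $g_W\colon W_1\to W_2$ and $f\colon W_1\to S_2$ of $g$.
The equation $dg=0$ shows that $dg_S$ and $dg_W$ are divisible by $t^{n-2}$, and that
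\begin{equation}\label{cycle}
df=\pm\kappa t^{n-2}(g_Sc_1-c_2g_W).
\end{equation}
For complexes over $\BB$, we have $\Hom_t/t^{n-1}=\bHom\otimes\C[t]/(t^{n-1})$ as complexes. Since
$n\ge3$, the constant terms $\bar g_S$ and $\bar g_W$ are cycles in $\bHom$. The coefficient of
$t^{n-2}$ in \eqref{cycle} shows that $\bar g_Sc_1=c_2\bar g_W$ in cohomology. By
Proposition~\ref{obstruction}(a), the class of $\bar g_S$ is $\eps(g)\gamma$. By
Proposition~\ref{obstruction}(b), $\eps(g)=0$. Hence $s_{P,r}(K')=2$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{main}(c))]
For either knot, $\eps$ maps the homology of $C_P$ modulo torsion to
$\C[t,x_1]/(t^nP(x_1/t))$. After inverting $t$, this map is the direct sum of the corresponding maps
for the $n$ roots of $P$, and we have seen that each of those is nonzero. So it is injective.

For $K$, its image contains $1$. For $K'$ it does not: since $P''$ has degree $n-2$, some root $r$
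of $P$ has $P''(r)\ne0$, and specializing to $x_1=rt$ would contradict the previous proof. So the
Rees module of $H_P(K)$ has a nonzero element of degree $0$, and that of $H_P(K')$ has none.
\end{proof}

For part (a), take $P=x^n-1$ and $r=1$, so that $\kappa\ne0$. Put $j=q+2nh$.

\begin{lemma}\label{torsion}
Let $g$ be a homogeneous torsion class in the homology of $C_{P,r}(K)$ or $C_{P,r}(K')$. If
$t^ng\ne0$, then $j(t^ng)<0$.
\end{lemma}
\begin{proof}
We treat $K'$. The proof for $K$ is the same, with $T\cdot A$ in place of $X_2$. By
\eqref{splitting}, we may regard $g$ as a class in $\Hom_t(X_1,X_2)$. Applying
Lemma~\ref{retraction} twice gives
\[t^ng=\iota_2\,g'\,\pi_1,\qquad\text{where }g'=t^{n-2}\pi_2\,g\,\iota_1 .\]
Here $g'$ is a torsion class in $\Hom_t(S_1,S_2)$, and $j(t^ng)=j(g')+2$. So it suffices to show that
all torsion in the cohomology of $\Hom_t(S_1,S_2)$ has $j\le-2n-2$.

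Full twists are central, and multiplication by $L$ on the right is an equivalence that commutes with
$w$ and $a$. Hence $\Hom_t(S_1,S_2)\simeq\Hom_t(A\cdot Y,A)$. Let $M=\Hom_\BB(A\cdot Y,A)$. The maps
that vanish on $A\cdot B$ form a subcomplex of $M$. Its cohomology is that of
\[E\xto{a}E\xto{u}E\xto{a}E\xto{u}E\xto{a}E\xto{u}E,\]
namely $u\C[u]$ in degree $-6$ and $\C[a]$ in degree $0$. The latter is mapped isomorphically by
$\eps\colon M\to\C[a]$. So, up to quasi-isomorphism, $\ker\eps$ is built from $u\C[u]$ and from the
terms of $\Hom(A\cdot B,A)$. These modules are free over $\C[w]$ and killed by $a$.

The generator of $u\C[u]$ has $j=2-6n$. The five terms of $A$, in the order of Lemma~\ref{zigzags}, have
\[j=-2,\quad 0,\quad 2n-1,\quad 4n-3,\quad 2n-2,\]
and the term $B$ of $Y$ has $j=8n-1$. So every summand of $A\cdot B$ has $j\ge8n-3$. The generators of
$\Hom(B,I)$ and $\End(B)$ over $\C[w]$ have degree at most $2$. All the generators in question therefore have
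\[j\le(4n-3)-(8n-3)+2=2-4n .\]

Now tensor with $\C[t]\otimes\Lambda[\theta_1,\theta_2]$. The module $\C[a]$ contributes the torsion-free
module $\C[t]\otimes\Lambda[\theta_1]$, so all torsion comes from $\ker\eps$. Each of the generators above
contributes a copy of $\C[t]/(t^{n-1})$. Thus all torsion has $j\le2-4n+2(n-2)=-2n-2$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{main}(a))]
Let $C$ be $C_{P,r}(K)$ or $C_{P,r}(K')$. The sum in the theorem is the Euler characteristic of the part
of $H(C/t^n)$ with $j=0$. Up to homotopy, $C$ is the direct sum of one copy of $\C[t]$ and of complexes
$\C[t]e'\to\C[t]e$ with $de'=t^me$. For such a summand, $j(e')=j(e)+2m-2n$.

If $m\le n$, the summand contributes the classes $t^le$ and $t^{n-m+l}e'$ for $0\le l<m$. For each $l$,
these two have the same value of $j$ and adjacent homological degrees, so they cancel.

If $m>n$, it contributes $t^le$ and $t^le'$ for $0\le l<n$. All of these have $j\le j(t^{m-1}e)$, which is
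negative by Lemma~\ref{torsion}.

The free summand contributes classes with $h=0$ and $j=s_n,\ s_n+2,\ \dots,\ s_n+2n-2$. By part (b), one
of them has $j=0$ for $K$, and none does for $K'$.
\end{proof}

\end{document}
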